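\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheoremstyle{dash}{}{}{\itshape}{}{\bfseries}{.--}{ }{}
\theoremstyle{dash}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\E}{\mathbf E}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\p}{\mathfrak p}
\renewcommand{\refname}{REFERENCES}

\begin{document}

\begin{center}
\textbf{ON THE SIZE OF THE CHERN NUMBERS\\ OF IRREDUCIBLE SYMPLECTIC MANIFOLDS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

This note shows that the generalized Kummer varieties $K_n(A)$, whose Euler characteristic was computed in [GS] and [D] and whose other Chern numbers were computed in [N2], already exhibit the extreme orders of magnitude possible for an irreducible symplectic manifold. For \emph{every} such manifold $X$ (compact K\"ahler, of dimension $2n$), we prove
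$$\int_X\td^{1/2}\ \ge\ (n+1)\Bigl(\frac29\Bigr)^n
\qquad\text{and}\qquad
\Bigl|\int_Xc_{2k_1}\cdots c_{2k_r}\Bigr|\ \le\ (54\,n)^n ,$$
and, for every nef and big line bundle $L$ on $X$,
$$\frac29\ \le\ h^0(X,L)^{1/n}-\Bigl(\frac{L^{2n}}{(2n)!}\Bigr)^{1/n}\ \le\ \frac92$$
(theorem \ref{main}). Nothing is assumed about the deformation type or the Betti numbers. The orders of growth are optimal: on $K_n(A)$, the $n$-th root of $\int\td^{1/2}$ tends to $e/4$, and $\int c_2^n\ge(2n)^n$.

Hitchin and Sawon proved in [HS] that $\int\td^{1/2}$ is positive and measures the $L^2$-norm of the curvature. Jiang proved in [J] that it is at most $1$, and bounded the Riemann--Roch polynomial from below; our estimates go in the opposite direction. Better constants are known in dimensions $4$ ([Gu]) and $6$ ([FWWZ]). When $b_2\ge5$, there are finitely many deformation types in each dimension ([EFGMS], [EM]), but this gives no rate of growth. We say nothing about the \emph{signs} of the Chern numbers, and our bound is presumably far from optimal for the Euler characteristic itself.

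The main tool is a Hodge index theorem on the holonomy bundle $P$ of $X$ (theorem \ref{index}). Since $H^{2,0}(X)$ is a line, such a theorem for $(2,0)$-forms on $X$ would be empty. On $P$, however, each component of the curvature gives a closed semipositive horizontal $(2,0)$-form, and the characteristic numbers of $X$ are averages of the volumes of these forms. We follow the usual proof of the Khovanskii--Teissier inequalities ([Gr]), using the quaternionic calculus of [A] and [AV]. The Laplace equation that occurs is no longer elliptic, but it can be solved because the holonomy is all of $\Sp(n)$. Our forms are partial Rozansky--Witten contractions ([RW]). Their pointwise positivity is essentially what underlies the positivity of the signed Segre forms in [FWWZ]; see also [DGLS] for orbital averages in quaternion-K\"ahler geometry.

\section{The holonomy bundle $P$}

Choose a hyperk\"ahler metric on $X$, with complex structures $I,J,K$ and holomorphic symplectic form $\sigma=\omega_J+i\omega_K$. Let $M$ be one real tangent space of $X$, with all these structures; its automorphism group is $\Sp(n)$. Let $V\subset M\otimes\C$ be the space of vectors of type $(1,0)$ for $I$. The map $j(u)=J\bar u$ is an antilinear endomorphism of $V$ with square $-1$, and $(u|w)=\sigma(u,jw)$ is a Hermitian scalar product. Fix an orthonormal basis $e_1,je_1,\dots,e_n,je_n$, with dual basis $\theta_1,\theta'_1,\dots,\theta_n,\theta_n'$, so that $\sigma=\sum\theta_a\wedge\theta'_a$.

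Define an antilinear automorphism of the algebra $\bigwedge V^*$ by
$$\alpha^\dagger(u_1,\dots,u_p)=\overline{\alpha(ju_1,\dots,ju_p)}\ .$$
A $2$-form $\alpha$ is \emph{real} if $\alpha^\dagger=\alpha$, that is, if $H_\alpha(u,w)=\alpha(u,jw)$ is Hermitian. It is \emph{positive} (resp.\ \emph{semipositive}) if $H_\alpha$ is. For $\beta\in V^*$, the form $\beta^\dagger\wedge\beta$ is real and semipositive, because
\begin{equation}\label{rankone}
(\beta^\dagger\wedge\beta)(u,ju)=|\beta(u)|^2+|\beta(ju)|^2 .
\end{equation}

If $\alpha$ is real, the eigenspaces of $H_\alpha$ are stable by $j$, so that $\alpha$ is conjugate under $\Sp(n)$ to a form $\sum f_a\theta_a\wedge\theta'_a$ with $f_a\in\R$. Hence $(\alpha+t\sigma)^n=\prod(f_a+t)\,\sigma^n$. The polynomial $\alpha\mapsto\alpha^n/\sigma^n$ is therefore hyperbolic, and its cone consists of the positive forms. G\aa rding's theory ([Ga]; see also [A]) gives two facts. First, a product of $n$ semipositive forms is a non-negative multiple of $\sigma^n$. Second, if $\Phi_1,\dots,\Phi_{n-1}$ are positive and $\alpha$ is real,
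\begin{equation}\label{garding}
\alpha\,\Phi_1\Phi_2\cdots\Phi_{n-1}=0\quad\Longrightarrow\quad
\alpha^2\,\Phi_2\cdots\Phi_{n-1}/\sigma^n\le0\ .
\end{equation}

Let $P\to X$ be the principal $\Sp(n)$-bundle of structure-preserving isomorphisms $M\to T_xX$, with the Levi-Civita connection. Each $u\in M\otimes\C$ defines a horizontal vector field $D_u$ on $P$, which is divergence-free for the natural probability measure on $P$. We view the curvature as a map $R:P\to\bigwedge^2M^*\otimes\mathfrak{sp}(n)$. The bracket $[D_u,D_w]$ is the vertical field defined by $-R(u,w)$, and $R(u,w)$ does not change when $I$, $J$ or $K$ is applied to both arguments. In particular, for $u,w\in V$,
\begin{equation}\label{type}
R(u,w)=R(Ju,Jw)=R(Ju,w)+R(u,Jw)=0\ .
\end{equation}

By a \emph{form on $P$} we mean a smooth map $P\to\bigwedge V^*$. No equivariance under $\Sp(n)$ is required. Let $\partial$ and $\partial_J$ be the antiderivations that kill the constant forms and are given on functions by
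$$(\partial f)(u)=D_uf\ ,\qquad(\partial_Jf)(u)=D_{Ju}f\qquad(u\in V)\ .$$
By (\ref{type}), we have $\partial^2=0$ and $\partial\partial_J=-\partial_J\partial$. The definitions give $(\partial\alpha)^\dagger=\partial_J\alpha^\dagger$ and $(\partial_J\alpha)^\dagger=-\partial\alpha^\dagger$. It follows that $\partial\partial_J\varphi$ is real for every real function $\varphi$. A form $\alpha$ is \emph{closed} if $\partial\alpha=0$; this is the case for the constant form $\sigma$.

If $\alpha=f\sigma^n$ is a form of top degree, we denote by $\langle\alpha\rangle$ the mean value of $f$ on $P$. Since the $D_u$ are divergence-free, Stokes' formula $\langle\partial\beta\rangle=0$ holds.

\begin{proposition}\label{laplace}
Let $\Pi$ be a product of $n-1$ closed positive $2$-forms on $P$, and let $f$ be a smooth real function on $P$ with mean value $0$. There is a smooth real function $\varphi$ such that $\partial\partial_J\varphi\wedge\Pi=f\sigma^n$.
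\end{proposition}

\begin{proof}
Define a real operator $\Delta$ by $\partial\partial_J\varphi\wedge\Pi=(\Delta\varphi)\sigma^n$. For real functions $\varphi$ and $\psi$, Stokes' formula gives
\begin{equation}\label{dirichlet}
\int_P\psi\,\Delta\varphi=\bigl\langle(\partial\varphi)^\dagger\wedge\partial\psi\wedge\Pi\bigr\rangle\ .
\end{equation}
At each point, $(\beta,\gamma)\mapsto\beta^\dagger\wedge\gamma\wedge\Pi/\sigma^n$ is a Hermitian form on $V^*$. It is positive definite, because each factor of $\Pi$ is at least $c\sigma$ for some $c>0$, and $\beta^\dagger\wedge\beta\wedge\sigma^{n-1}=|\beta|^2\sigma^n/n$. The horizontal derivative of a real function $\varphi$ is determined by $\partial\varphi$. Taking real parts in (\ref{dirichlet}), we get
$$\Delta=\sum_{l=1}^{4n}Y_l^*Y_l\ ,$$
where $Y_1,\dots,Y_{4n}$ is a smooth real frame of the horizontal distribution.

The vertical parts of the iterated brackets of horizontal fields span, at each point, the infinitesimal holonomy algebra. The metric is Ricci-flat, hence real analytic, so this algebra is the whole holonomy algebra ([KN], ch.~II, \S10). The latter is $\mathfrak{sp}(n)$ because $X$ is irreducible. Thus the $Y_l$ and their brackets span the tangent space of $P$ at every point.

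By H\"ormander's theorem ([H]), $\Delta$ is hypoelliptic, and $\|\varphi\|^2+\sum\|Y_l\varphi\|^2$ dominates the square of a Sobolev norm of positive order. As $P$ is compact, the Friedrichs extension of $\Delta$ has compact resolvent, and its image is the orthogonal complement of its kernel. A function in the kernel is smooth and is killed by the $Y_l$, hence is constant. So $f=\Delta\varphi$ for some $\varphi$, which is smooth by hypoellipticity.
\end{proof}

\begin{theorem}\label{index}
Assume $n\ge2$. Let $\Phi_1,\dots,\Phi_{n-1}$ be closed semipositive $2$-forms on $P$, and set $\Psi=\Phi_2\cdots\Phi_{n-1}$. Every closed real $2$-form $\alpha$ on $P$ satisfies
$$\langle\alpha\,\Phi_1\Psi\rangle^2\ \ge\ \langle\alpha^2\,\Psi\rangle\,\langle\Phi_1^2\,\Psi\rangle\ .$$
\end{theorem}

\begin{proof}
Replacing $\Phi_l$ by $\Phi_l+\varepsilon\sigma$ and letting $\varepsilon$ go to $0$, we may assume that the $\Phi_l$ are positive. Adding a real multiple of $\Phi_1$ to $\alpha$ does not change the difference between the two sides, so we may also assume $\langle\alpha\,\Phi_1\Psi\rangle=0$.

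By prop.~\ref{laplace}, there is a real form $\alpha'=\alpha+\partial\partial_J\varphi$ such that $\alpha'\,\Phi_1\Psi$ vanishes at every point. By (\ref{garding}), we have $\langle\alpha'^2\,\Psi\rangle\le0$. Since
$$(\alpha'^2-\alpha^2)\,\Psi=\partial\bigl(\partial_J\varphi\wedge(\alpha+\alpha')\,\Psi\bigr)\ ,$$
Stokes' formula gives $\langle\alpha^2\,\Psi\rangle\le0$.
\end{proof}

\begin{corollary}\label{concave}
Let $\Phi$ be a closed semipositive $2$-form on $P$. The numbers $u_k=\langle\Phi^k\sigma^{n-k}\rangle$ satisfy $u_k^2\ge u_{k-1}u_{k+1}$ for $0<k<n$, and $0\le u_k\le u_1^k$ for $0\le k\le n$.
\end{corollary}

\begin{proof}
For the first assertion, take $\alpha=\sigma$, $\Phi_1=\Phi$ and $\Psi=\Phi^{k-1}\sigma^{n-k-1}$ in the theorem. When $\Phi$ is positive, the $u_k$ are positive and $u_0=1$, so the second assertion follows from the first. The general case is obtained by passing to the limit.
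\end{proof}

\section{The forms $\Phi_\xi$}

Let $\p=i\,\mathfrak{sp}(n)$ be the space of Hermitian endomorphisms of $V$ that anticommute with $j$. For $\xi=\xi_1+i\xi_2$ in $\p\otimes\C$, with $\xi_1,\xi_2\in\p$, set $|\xi|^2=\Tr\xi_1^2+\Tr\xi_2^2$, and define $F_\xi:P\to\bigwedge^2M^*\otimes\C$ by
$$iF_\xi=\frac1{4\pi}\Tr(\xi R)\ .$$
This is a form of type $(1,1)$, with real values on $M$ when $\xi\in\p$. The vectors $\bar e_a$ and $Je_a=\overline{je_a}$ form a basis of $\bar V$, so that
$$F_\xi=\sum_a\bigl(\beta_a\wedge\bar\theta_a+\beta'_a\wedge\bar\theta'_a\bigr)\ ,$$
where $\beta_a(u)=F_\xi(u,\bar e_a)$ and $\beta'_a(u)=F_\xi(u,Je_a)$ for $u\in V$. We set
$$\Phi_\xi=\sum_a\beta_a\wedge\beta'_a\ .$$

The part of $\exp(i\beta_a\bar\theta_a+i\beta_a'\bar\theta'_a+\bar\theta_a\bar\theta'_a)$ which is divisible by $\bar\theta_a\bar\theta'_a$ is $(1+\beta_a\beta'_a)\bar\theta_a\bar\theta'_a$. Taking the product over $a$, we obtain, for every scalar $z$, the following identity in top degree:
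\begin{equation}\label{berezin}
\bigl[\exp(iF_\xi+z\sigma+\bar\sigma)\bigr]_{4n}=\frac1{(n!)^2}\,(\Phi_\xi+z\sigma)^n\,\bar\sigma^n .
\end{equation}
It shows in particular that $\langle\Phi_\xi^k\sigma^{n-k}\rangle$ does not change when $\xi$ is conjugated by an element of $\Sp(n)$, since this amounts to a right translation on $P$.

\begin{lemma}\label{forms}
The form $\Phi_\xi$ is closed. It is real and semipositive when $\xi\in\p$. In general, one has at every point
$$\bigl|\Phi_\xi^k\,\sigma^{n-k}/\sigma^n\bigr|\ \le\ (\Phi_{\xi_1}+\Phi_{\xi_2})^k\,\sigma^{n-k}/\sigma^n .$$
\end{lemma}

\begin{proof}
Let $u,w\in V$ and $\bar v\in\bar V$. Since $R(u,w)=0$, the second Bianchi identity reads $D_uR(w,\bar v)=D_wR(u,\bar v)$. Hence $\beta_a$ and $\beta'_a$ are closed, and so is $\Phi_\xi$.

If $\xi\in\p$, we have $\beta_a^\dagger(u)=F_\xi(Ju,e_a)=-\beta'_a(u)$ by (\ref{type}), so that $\Phi_\xi=\sum\beta_a^\dagger\wedge\beta_a$ is semipositive.

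For arbitrary $\xi$, consider the Hermitian form
$$B_\xi(u)=\sum_a\bigl(|\beta_a(u)|^2+|\beta'_a(u)|^2\bigr)\ .$$
When $\xi\in\p$, it is equal to $H_{\Phi_\xi}(u,u)$ by (\ref{rankone}). The invariance of $R$ under $J$ gives $B_\xi(ju)=B_{\xi_1-i\xi_2}(u)$. Setting $\Xi=\Phi_{\xi_1}+\Phi_{\xi_2}$, we get from the parallelogram law
$$H_\Xi(u,u)=\tfrac12\bigl(B_\xi(u)+B_\xi(ju)\bigr)\ .$$

Let $W\subset V$ be the span of $k$ of the pairs $(e_a,je_a)$; we compute determinants and Pfaffians on $W$ in that basis. The forms $\Phi_\xi$ and $B_\xi$ are the pull-backs, by the same linear map, of the standard symplectic and Hermitian forms on $\C^{2n}$. Therefore $|\Phi_\xi(u,w)|^2\le B_\xi(u)B_\xi(w)$, which implies $|\Pf(\Phi_\xi|_W)|^2\le\det(B_\xi|_W)$. The forms $B_\xi$ and $B_\xi\circ j$ have the same determinant on $W$, and the determinant is log-concave on semipositive Hermitian forms, so that
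$$|\Pf(\Phi_\xi|_W)|\le\det(H_\Xi|_W)^{1/2}=\Pf(\Xi|_W)\ .$$
For any $2$-form $\alpha$, the number $\alpha^k\sigma^{n-k}/\sigma^n$ is the average of $\Pf(\alpha|_W)$ over the $\binom nk$ choices of $W$. The inequality follows.
\end{proof}

Since $\mathfrak{sp}(n)$ is simple, the invariant quadratic form $\xi\mapsto\langle\Phi_\xi\,\sigma^{n-1}\rangle$ on $\p$ is equal to $\kappa|\xi|^2$ for some constant $\kappa\ge0$.

\begin{proposition}\label{orbit}
For all $\xi\in\p\otimes\C$ and $0\le k\le n$, one has
$$\bigl|\langle\Phi_\xi^k\,\sigma^{n-k}\rangle\bigr|\le\bigl(\kappa|\xi|^2\bigr)^k .$$
\end{proposition}

\begin{proof}
Use lemma \ref{forms}, then apply cor.~\ref{concave} to $\Phi_{\xi_1}+\Phi_{\xi_2}$, for which $u_1=\kappa|\xi|^2$.
\end{proof}

\section{The Segre classes of $X$}

Set $a(X)=\int_X\td^{1/2}$; this number is positive ([HS]). By a theorem of Nieper-Wi\ss kirchen ([N1]), there is a positive multiple $\lambda$ of the Beauville quadratic form such that
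\begin{equation}\label{nieper}
\int_X\td^{1/2}\exp(\alpha)=a(X)\,(1+\lambda(\alpha))^n\qquad\text{for all }\alpha\in H^2(X,\R)\ .
\end{equation}
We rescale the metric so that $\lambda(\sigma+\bar\sigma)=1$. For a polynomial $\gamma$ in the Chern classes of $X$, we set
$$Q_\gamma(z)=\int_X\gamma\exp(z\sigma+\bar\sigma)\ .$$
The coefficient of $z^{n-k}$ involves only the component of $\gamma$ in $H^{4k}(X)$. The Fujiki relations (see [J], \S2.2) say that $\int_X\gamma\exp(\alpha)=Q_\gamma(\lambda(\alpha))$ for all $\alpha\in H^2(X,\R)$. Since $\td^{1/2}=1+c_2/24+\cdots$, formula (\ref{nieper}) gives
\begin{equation}\label{low}
Q_1(z)=a(X)\,z^n\ ,\qquad Q_{c_2}(z)=24\,n\,a(X)\,z^{n-1} .
\end{equation}

Let $\pm x_1,\dots,\pm x_n$ be the Chern roots of $X$ and let $y_l=-x_l^2$, so that $c_{2k}$ is the $k$-th elementary symmetric function of the $y_l$. If $s=c^{-1}$ is the total Segre class, we set
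$$h(t)=\prod_{l=1}^n\frac1{1-ty_l}=\sum_k(-1)^ks_{2k}\,t^k .$$

We now write products of such classes as averages of the forms $\exp(iF_\xi)$. For $v\in V$, let
$$\mu(v)=(\,\cdot\,|v)\,v-(\,\cdot\,|jv)\,jv\ \in\ \p\ .$$
One has $|\mu(v)|^2=2|v|^4$, and $\Tr(\mu(v)\eta)=2(\eta v|v)$ for all $\eta\in\p\otimes\C$. Let $v$ be random, with the Gaussian density $\pi^{-2n}e^{-|v|^2}$, and let $\E$ denote the expectation. Then
\begin{equation}\label{gauss}
\E\exp\bigl(\Tr(\mu(v)\eta)\bigr)=\det(1-2\eta)^{-1}
\end{equation}
as formal power series in $\eta$. Moreover, $\E|v|^{4k}=2n(2n+1)\cdots(2n+2k-1)$. We set
$$m_k=\frac{\E|v|^{4k}}{(\E|v|^4)^k}=\prod_{l=0}^{k-1}\frac{(2n+2l)(2n+2l+1)}{2n(2n+1)}\ .$$
For $k\le n$, the inequality of the arithmetic and geometric means gives
\begin{equation}\label{mk}
m_k\le\prod_{l=0}^{k-1}\Bigl(1+\frac ln\Bigr)^2\le\Bigl(\frac94\Bigr)^k .
\end{equation}

\begin{lemma}\label{moments}
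Let $v_1,\dots,v_r$ be independent copies of $v$, let $\tau_1,\dots,\tau_r$ be complex numbers, and let $\xi=\sum\tau_b\,\mu(v_b)$. For all $k\ge1$,
$$\E|\xi|^{2k}\le\Bigl(\sum|\tau_b|^2\Bigr)^k\,\E|\mu(v)|^{2k} .$$
\end{lemma}

\begin{proof}
Assume first that the $\tau_b$ are real. Let $\eta\in\p$, with eigenvalues $\pm\eta_1,\dots,\pm\eta_n$. By (\ref{gauss}), we have the identity of formal series in $T$
$$\E\exp\bigl(T\Tr(\xi\eta)\bigr)=\prod_{b,l}\frac1{1-4T^2\tau_b^2\eta_l^2}
=\exp\sum_{p\ge1}\frac{(2T)^{2p}}p\Bigl(\sum_b\tau_b^{2p}\Bigr)\Bigl(\sum_l\eta_l^{2p}\Bigr)\ .$$
All the terms are non-negative, and $\sum\tau_b^{2p}\le(\sum\tau_b^2)^p$. Comparing with the case $r=1$, we get
$$\E\bigl[\Tr(\xi\eta)^{2k}\bigr]\le\Bigl(\sum\tau_b^2\Bigr)^k\,\E\bigl[\Tr(\mu(v)\eta)^{2k}\bigr]\ .$$
Averaging over $\eta$ in the unit sphere of $\p$ proves the lemma in this case.

In general, $|\xi|^2=|\xi_1|^2+|\xi_2|^2$, where $\xi_1$ and $\xi_2$ are built from the real and imaginary parts of the $\tau_b$. We conclude with the triangle inequality in $L^k$.
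\end{proof}

\begin{proposition}\label{master}
Let $t_1,\dots,t_r$ be complex numbers and let $\gamma=h(t_1)\cdots h(t_r)$. For $0\le k\le n$, the coefficient of $z^{n-k}$ in $Q_\gamma(z)$ has absolute value at most
$$a(X)\binom nk\,m_k\,\Bigl(24\sum|t_b|\Bigr)^k\ \le\ a(X)\binom nk\Bigl(54\sum|t_b|\Bigr)^k .$$
\end{proposition}

\begin{proof}
Choose square roots $\tau_b$ of the $t_b$ and define $\xi$ as in lemma \ref{moments}. The Chern--Weil form of $h(t_b)$ is $\det(1-\tau_bR/2\pi)^{-1}$. By (\ref{gauss}), the Chern--Weil form of $\gamma$, pulled back to $P$, is $\E\exp(iF_\xi)$. By (\ref{low}), we have $\int_X\sigma^n\bar\sigma^n=(n!)^2a(X)$, so that (\ref{berezin}) yields
\begin{equation}\label{average}
Q_\gamma(z)=a(X)\sum_{k=0}^n\binom nk\,\E\langle\Phi_\xi^k\,\sigma^{n-k}\rangle\,z^{n-k} .
\end{equation}

Apply this formula to $h(1)=1+c_2+\cdots$ and compare the coefficient of $z^{n-1}$ with (\ref{low}). We find $\kappa\,\E|\mu(v)|^2=24$, hence
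\begin{equation}\label{kappa}
\kappa^k\,\E|\mu(v)|^{2k}=24^k\,m_k\ .
\end{equation}
Prop.~\ref{orbit} and lemma \ref{moments} now give
$$\bigl|\E\langle\Phi_\xi^k\,\sigma^{n-k}\rangle\bigr|\le\kappa^k\,\E|\xi|^{2k}\le m_k\Bigl(24\sum|t_b|\Bigr)^k .$$
The second inequality of the statement follows from (\ref{mk}).
\end{proof}

For a single Segre class, one gets more than an upper bound. The non-negativity in the next statement is due to [FWWZ].

\begin{proposition}
Write $Q_{h(1)}(z)=a(X)\sum_k\binom nk24^km_k\,u_k\,z^{n-k}$. The sequence $u_0,\dots,u_n$ is non-negative and log-concave, and $u_0=u_1=1$.
\end{proposition}

\begin{proof}
The group $\Sp(n)$ is transitive on the unit sphere of $V$. Hence $\mu(v)$ is conjugate to $\sqrt\kappa\,|\mu(v)|\,\xi_0$, for a fixed $\xi_0\in\p$ with $\kappa|\xi_0|^2=1$. By (\ref{average}) and (\ref{kappa}), we have $u_k=\langle\Phi_{\xi_0}^k\sigma^{n-k}\rangle$, and cor.~\ref{concave} applies.
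\end{proof}

\section{The Chern numbers of $X$}

Write the Riemann--Roch polynomial of $X$ as
$$Q_{\td}(z)=a(X)\sum_{k=0}^nr_k\,z^{n-k}\ ,$$
so that $\chi(X,L)=Q_{\td}(\lambda(c_1(L)))$ for every line bundle $L$. Jiang proved ([J], \S5) that
\begin{equation}\label{jiang}
r_k\ge\binom{2n-k+1}k\qquad\text{for }0\le k\le n\ .
\end{equation}
Since $a(X)\,r_n=\chi(X,\mathcal O_X)=n+1$, the case $k=n$ is his inequality $a(X)\le1$.

\begin{theorem}\label{main}
Let $X$ be an irreducible symplectic manifold of dimension $2n$.

\smallskip
{\rm a)} One has $r_k\le\binom nk2^km_k\le\binom nk(9/2)^k$ for $0\le k\le n$. In particular,
$$\int_X\td^{1/2}\ge(n+1)\Bigl(\frac29\Bigr)^n .$$

{\rm b)} For all positive integers $k_1,\dots,k_r$ with sum $n$,
$$\Bigl|\int_Xc_{2k_1}\cdots c_{2k_r}\Bigr|\le(54\,n)^n
\qquad\text{and}\qquad
\Bigl|\int_Xs_{2k_1}\cdots s_{2k_r}\Bigr|\le\frac{(54\,n)^n}{k_1^{k_1}\cdots k_r^{k_r}}\ .$$

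{\rm c)} Let $L$ be a nef and big line bundle on $X$ and let $\nu=(L^{2n}/(2n)!)^{1/n}$. Then
$$\Bigl(\nu+\frac29\Bigr)^n\le h^0(X,L)\le\Bigl(\nu+\frac92\Bigr)^n .$$
\end{theorem}

\begin{proof}
The product formula for the hyperbolic sine gives
$$\td=\prod_{l=1}^n\Bigl(\frac{x_l/2}{\sinh(x_l/2)}\Bigr)^2=\prod_{b\ge1}h\Bigl(\frac1{4\pi^2b^2}\Bigr)^2 ,$$
where the last product converges in $H^*(X,\R)$. Since $2\sum_b1/(4\pi^2b^2)=1/12$, prop.~\ref{master}, applied to the partial products, gives the bound on $r_k$. As $a(X)\,r_n=n+1$, this proves a).

Let $g$ be a unitary matrix of size $k$, with eigenvalues $t_1,\dots,t_k$, and set $h(g)=h(t_1)\cdots h(t_k)$. Cauchy's identity reads $h(g)=\sum_\rho S_\rho(t)\,S_\rho(y)$, where $S_\rho$ is the Schur function of the partition $\rho$. The orthogonality of the characters of $\mathrm U(k)$ gives
$$c_{2k}=\int_{\mathrm U(k)}h(g)\,\overline{\det g}\;dg$$
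for the Haar probability measure. Therefore $c_{2k_1}\cdots c_{2k_r}$ is an average of classes $\zeta\,h(t_1)\cdots h(t_n)$, where $\zeta$ and all the $t_b$ have absolute value $1$. By prop.~\ref{master} with $k=n$, the integral of each of these classes has absolute value at most $a(X)(54n)^n\le(54n)^n$.

Up to sign, $\int_Xs_{2k_1}\cdots s_{2k_r}$ is the coefficient of $t_1^{k_1}\cdots t_r^{k_r}$ in the polynomial $\int_Xh(t_1)\cdots h(t_r)$. This polynomial is bounded by $(54n)^n$ on the torus $|t_b|=k_b$, and Cauchy's estimate completes the proof of b).

Finally, let $z=\lambda(c_1(L))$. This number is positive, and $\nu=a(X)^{1/n}z$ by (\ref{low}). By the Kawamata--Viehweg vanishing theorem, $h^0(X,L)=Q_{\td}(z)$. From (\ref{jiang}) and a), we have $\binom nk\le r_k\le\binom nk(9/2)^k$, hence
$$\bigl(\nu+a(X)^{1/n}\bigr)^n\le h^0(X,L)\le\Bigl(\nu+\frac92\,a(X)^{1/n}\Bigr)^n .$$
Since $2/9\le a(X)^{1/n}\le1$, this proves c).
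\end{proof}

With the normalization of [HS], the $L^2$-norm of the curvature satisfies $\|R\|^{2n}=(192\pi^2n)^n\,a(X)\operatorname{vol}(X)^{n-1}$. It is therefore determined by the volume, up to a factor independent of the dimension.

\begin{corollary}
Every compact Riemannian manifold $X$ of dimension $4n$ with holonomy $\Sp(n)$ satisfies
$$\frac29\ \le\ \frac{\|R\|^2}{192\,\pi^2\,n\,\operatorname{vol}(X)^{1-1/n}}\ \le\ 1\ .$$
\end{corollary}

It remains to compare the theorem with the generalized Kummer variety $K_n(A)$, of dimension $2n$, attached to an abelian surface $A$.

\begin{proposition}\label{kummer}
One has
$$a(K_n(A))=\frac{(n+1)^{n+1}}{4^n\,n!}\qquad\text{and}\qquad\int_{K_n(A)}c_2^n\ \ge\ 2^n(n+1)^{n+2} .$$
\end{proposition}

\begin{proof}
In terms of the Beauville form $q$, the Riemann--Roch polynomial of $K_n(A)$ is $(n+1)\binom{q/2+n}n$ (see [J], \S1.1). We have $r_0=1$ and $r_1=2n$ by (\ref{low}). Comparing the two leading coefficients gives $q/2=(n+1)\lambda/4$, and then the well-known value of $a(K_n(A))$.

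For the inequality, we use a computation of Oberdieck, Song and Voisin ([OSV], \S3). They write $\operatorname{ch}_2=-c_2$ on $A^{[n+1]}$ as a sum
$$\sum_{l+l'=4}(-1)^{l'+1}\,\mathfrak G_l\mathfrak G_{l'}(\Delta_A)$$
of tautological classes. In their proof of the positivity of the signed Chern character numbers of $K_n(A)$, they show that every non-zero term in the resulting expansion of $\int_{K_n(A)}\operatorname{ch}_2^n$ has sign $(-1)^n$. Keeping only the term where $l=l'=2$ in each factor, we get
$$\int_{K_n(A)}c_2^n\ \ge\ \int_{K_n(A)}\bigl(\mathfrak G_2\mathfrak G_2(\Delta_A)\bigr)^n .$$

The class $\mathfrak G_2\mathfrak G_2(\Delta_A)$ comes from the symmetric product, and its pull-back to $A^{n+1}$ is twice the sum of the diagonals $\Delta_{bb'}$, for $b<b'$. The variety $K_n(A)$ maps birationally onto the quotient by $\mathfrak S_{n+1}$ of the kernel of the sum morphism $A^{n+1}\to A$. On this kernel, a product of $n$ diagonals has degree $(n+1)^4$ if the corresponding edges form a tree, and degree $0$ otherwise. There are $(n+1)^{n-1}$ trees on $n+1$ labelled vertices, so the last integral is
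$$\frac{2^n\,n!\,(n+1)^{n-1}(n+1)^4}{(n+1)!}=2^n(n+1)^{n+2} .\eqno{\qedhere}$$
\end{proof}

\begin{corollary}
As $X$ runs through all irreducible symplectic manifolds of dimension $2n$, the largest absolute value of a Chern number of $X$ lies between $(2n)^n$ and $(54\,n)^n$, and the smallest value of $\int_X\td^{1/2}$ lies between $(n+1)(2/9)^n$ and $(n+1)(e/4)^n$.
\end{corollary}

\begin{proof}
Combine theorem \ref{main}, prop.~\ref{kummer} and the inequality $(n+1)^n\le e^n\,n!$.
\end{proof}

\end{document}
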